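\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainprop}{Main Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{KP}{Theorem (Koebe Principle)}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Periodic points of renormalization]{Periodic points of renormalization for interval maps with critical points of arbitrary orders}
\author{Claude}
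\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider interval maps with finitely many turning and inflection points, each with its own real order greater than one and its own left--right asymmetry.

We prove that renormalization has periodic points of every combinatorial type, subject only to the necessary condition that the type carries the list of orders and asymmetries to itself. This extends a theorem of Martens on symmetric unimodal maps. We also show that every path of admissible orders and asymmetries is covered by a continuum of periodic points. The proof combines real {\it a priori} bounds for long periods with a mod $p$ congruence for the fixed point index.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Feigenbaum \cite{Fei} and Coullet and Tresser \cite{CT} explained the universal geometry of period doubling by a fixed point of a {\it renormalization operator}. In their picture the geometry depends on the combinatorics and on the order of the critical point, and the order can be any real number greater than one.

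The first question about this picture is whether the fixed points exist. For maps with one symmetric turning point, Martens \cite{Mar} proved that they do, for all orders and all combinatorics. For interval maps with several critical points, the available constructions use polynomial-like maps. They require even integer orders, and so exclude non-integer orders, asymmetric critical points and inflection points.

\vspace{3mm}

\hfill\begin{minipage}{\dimexpr\textwidth-6mm}
{\it We settle the existence question for any finite number of power-law critical points. We prove real a priori bounds (Main Proposition), construct periodic points of renormalization of every combinatorial type (Theorem A), and continue them globally in the critical orders (Theorem B).}
\end{minipage}

\vspace{3mm}

\subsection{Background and definitions}

Suppose that an interval map has a cycle of periodic intervals, each containing at most one critical point. The first entry maps between the intervals that do contain one form a cyclic system of maps, each with a single critical point. Renormalization acts on such systems, and we work with them from the start, as in \cite{Sm1}.

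Let $I=[0,1]$. Given an {\it order} $\ell>1$ and an {\it asymmetry} $\kappa>0$, put $P(y)=|y|^\ell$ for $y\le 0$ and $P(y)=\kappa y^\ell$ for $y\ge0$.

\begin{definition}
The {\it standard fold} with parameter $t\in(0,1]$ is
$$Q(x)=t-A\,P(x-c),\qquad Q(0)=Q(1)=0 .$$
The {\it standard inflection} with parameter $t\in[0,1]$ is
$$Q(x)=t+A\sgn(x-c)P(x-c),\qquad Q(0)=0,\quad Q(1)=1 .$$
In both cases the boundary conditions determine $A>0$ and $c\in I$. For a fold, $c/(1-c)=\kappa^{1/\ell}$ does not depend on $t$.
\end{definition}

\begin{definition}
A {\it signature} $\Sigma$ assigns to each $j\in\Z/b\Z$ an order $\ell_j$, an asymmetry $\kappa_j$, and one of the labels {\it fold} and {\it inflection}. We require $j=0$ to be a fold. A {\it map of signature $\Sigma$} is a system $f=(f_j)$,
$$f_j=\psi_j^{-1}\circ Q_j: I_j\to I_{j+1}.$$
Here the {\it boxes} $I_j$ are copies of $I$, $Q_j$ is a standard map with the $j$-th data, and $\psi_j$ is an increasing homeomorphism of $I$. We call the $\psi_j$ the {\it inverse factors} of $f$.
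\end{definition}

We regard $f$ as a self-map of the disjoint union of the boxes. The critical point of $f_j$ is denoted $c_j$, and its critical value is $v_j=f_j(c_j)$. The parameter of $Q_j$ is $t_j=\psi_j(v_j)$. Thus $f$ is specified by $\Sigma$, $(\psi_j)$ and $(v_j)$, and two maps are equal when these data agree. Set
$$B=\max_j\, 2\ell_j\max\{\kappa_j,\kappa_j^{-1}\},\qquad \gamma=\frac1{1+B}.$$
For every fold, $\gamma\le c_j\le1-\gamma$.

\begin{definition}
A {\it combinatorial type} $\omega$ for $\Sigma$ consists of an integer $n\ge2$ and, for each $j$, a permutation $\pi_j$ of $\{1,\dots,n\}$ and an element $k_j$ of this set, such that:
\begin{itemize}
\item[--] if $j$ is a fold, $\pi_j$ increases on $\{1,\dots,k_j\}$ and decreases on $\{k_j,\dots,n\}$;
\item[--] if $j$ is an inflection, $\pi_j$ is the identity;
\item[--] the map $(j,k)\mapsto(j+1,\pi_j(k))$ is a single cycle, of length $N=bn$.
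\end{itemize}
\end{definition}

We number the pairs $(j,k)$ along this cycle by $i\in\Z/N\Z$, starting with $(0,k_0)$. The index $i$ belongs to the box $j=i \bmod b$. The indices of the pairs $(j,k_j)$ are called {\it central}, and are listed as
$$0=i_0<i_1<\dots<i_{b-1}<i_b=N .$$
A central index in the box of a fold is called {\it folding}.

\begin{definition}
An {\it $\omega$-cycle} of $f$ is a system of non-degenerate closed intervals $U_i\subset I_{i\bmod b}$ with the following properties.
\begin{itemize}
\item[--] The intervals in each box have disjoint interiors and are ordered according to $k$. The central one contains the critical point.
\item[--] If $i$ is not folding, $f$ maps $U_i$ homeomorphically onto $U_{i+1}$.
\item[--] If $i$ is folding, $f(U_i)\subset U_{i+1}$, and both endpoints of $U_i$ are mapped to the left endpoint of $U_{i+1}$.
\end{itemize}
\end{definition}

Choose affine charts $\xi_i:I\to U_i$ so that $\xi_{i+1}$ is increasing when $i$ is folding, and $\xi_{i+1}^{-1}\circ f\circ\xi_i$ is increasing when it is not. The orientations of these charts depend only on $\omega$. The {\it renormalization} of $f$ is the system
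\begin{equation}\label{ren}
(\cR_\omega f)_m=\xi_{i_{m+1}}^{-1}\circ f^{\,i_{m+1}-i_m}\circ\xi_{i_m},\qquad 0\le m<b .
\end{equation}
Its inverse factors are given in Lemma \ref{factors}. Its signature is denoted $\omega\Sigma$. The $m$-th entry of $\omega\Sigma$ is the entry of $\Sigma$ with number $i_m \bmod b$, except that $\kappa$ is replaced by $1/\kappa$ if $\xi_{i_m}$ is decreasing. In particular, $b$ and $B$ do not change. We write $\cR_\omega f=g$ when $g$ arises in this way from an $\omega$-cycle of $f$.

\begin{definition}\label{essential}
The map $f$ is {\it essential} if, whenever $j'$ is a fold and $j$ is the next fold in cyclic order, $c_j$ lies in the image of $f_{j-1}\circ\dots\circ f_{j'}$. Equivalently,
$$v_{j'}\ge\theta_{j'}:=(f_{j-1}\circ\dots\circ f_{j'+1})^{-1}(c_j)\quad\text{for every fold } j'.$$
\end{definition}

The {\it thresholds} $\theta_{j'}\in(0,1)$ depend only on the signature, the inverse factors and the critical values of the inflections.

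For an open interval $V$ let $\C_V=(\C\setminus\R)\cup V$. A real function on $V$ is a {\it Pick function} if it extends holomorphically to $\C_V$ with $\operatorname{Im}g(z)\operatorname{Im}z\ge0$. Let $\cP$ be the set of Pick functions on $(0,1)$ with values in $[0,1]$. A monotone map $g$ of an interval $J$ has {\it slope constant} $K$ if
\begin{equation}\label{slope}
\frac{|g(J_1)|}{|J_1|}\ge\frac1K\,\frac{|g(J_2)|}{|J_2|}\qquad\text{for all intervals }J_1\subset J_2\subset J .
\end{equation}
This is Muckenhoupt's $A_1$ condition for $|g'|$. We denote by $\cK_K$ the set of homeomorphisms of $I$ that belong to $\cP$ and have slope constant $K$.

\subsection{Statement of results}

\begin{mainprop}[{\it A priori} bounds]
There is a constant $K_0\ge1$, depending only on $b$ and $B$, with the following property. Let $f$ have inverse factors in $\cP$ and an $\omega$-cycle with $n$ intervals in each box, all contained in $[1/n,1-1/n]$. If $\cR_\omega f$ is essential, then its inverse factors belong to $\cK_{K_0}$.
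\end{mainprop}

The hypothesis on the position of the cycle is satisfied only when the period is long. Nevertheless, these bounds are enough to produce periodic points of all types, including the shortest.

\begin{thmA}[Periodic points]
Let $\Sigma_0$ be any signature. For $0\le h<q$, let $\omega_h$ be any combinatorial type for $\Sigma_h$, and put $\Sigma_{h+1}=\omega_h\Sigma_h$. There exists a map $f$ of signature $\Sigma_0$ with
$$\cR_{\omega_{q-1}}\circ\dots\circ\cR_{\omega_0}f=f$$
if and only if $\Sigma_q=\Sigma_0$. In that case $f$ can be chosen so that its inverse factors belong to $\cK_{K_0}$ and are real-analytic diffeomorphisms of $I$.
\end{thmA}

Types act on signatures by permuting entries and inverting asymmetries. So if the sequence of types restores the pattern of folds and inflections, a finite number of repetitions restores the whole signature. In particular, when all critical points are turning points, every periodic sequence of types is realized by a periodic point of renormalization, whatever the orders and asymmetries. For $q=1$, the multimodal map $F=f_{b-1}\circ\dots\circ f_0$ solves the Feigenbaum--Cvitanovi\'c equation $F=\xi_0^{-1}\circ F^n\circ\xi_0$.

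\begin{thmB}[Continuation]
Fix $\omega_0,\dots,\omega_{q-1}$. Let $\Sigma^\mu_0$, $0\le\mu\le1$, be a continuous path of signatures with the same labels, each satisfying $\Sigma^\mu_q=\Sigma^\mu_0$. Then there is a compact connected set of pairs $(\mu,f)$ which projects onto $[0,1]$, and in which every $f$ is a periodic point of signature $\Sigma_0^\mu$ as in Theorem A.
\end{thmB}

The topology here is that of uniform convergence of the inverse factors and convergence of the critical values. The signatures restored by a given sequence of types form a convex set in the coordinates $(\ell_j,\log\kappa_j)$. Hence, if there are only turning points, a continuum of periodic points runs from the symmetric quadratic case to any prescribed admissible signature.

The left and right orders of a critical point have to agree for such results to hold. Otherwise each rescaling multiplies the ratio of the two leading coefficients by a factor that lies on a fixed side of $1$, and no periodic point exists; see \cite{KvS} for what happens instead. We make no claim about uniqueness or hyperbolicity of the periodic points.

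\medskip

The quadratic period doubling fixed point was constructed by Lanford \cite{Lan}. Epstein \cite{Ep1,Ep2} used Pick functions to treat doubling and $p$-tupling for all real orders. Mestel and Osbaldestin \cite{MO} obtained a point of period two for doubling with an asymmetric turning point. The closest earlier result is the theorem of Martens \cite{Mar}, which corresponds to $b=1$, $\kappa=1$ in Theorem A.

For unimodal maps of even order much more is known, by the work of Sullivan \cite{Sul} and Lyubich \cite{Lyu}. Cruz and Smania \cite{CS} and Gorbovickis and Yampolsky \cite{GY} extended the hyperbolicity results to orders close to even integers. For bimodal maps, a renormalization horseshoe was proposed by MacKay and van Zeijts \cite{MvZ}. The rigorous multimodal theory is due to Smania \cite{Sm1,Sm2}, with an extension to unbounded combinatorics by Wang \cite{Wan}. It relies on complex bounds for analytic maps with turning points of even order.

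Our proof is not perturbative, and it uses none of these existence theorems. From \cite{Mar} we take the separation of a map into its diffeomorphic part and its critical value. The proof of the Main Proposition is a version of the shortest interval argument of Sullivan and of Blokh and Lyubich; see \cite[Chapter VI]{dMvS}, and \cite{vSV} for real bounds in the presence of inflection points. Lemma \ref{thurston} adapts the real fixed point argument for Thurston's pull-back map in \cite[Section II.4]{dMvS}.

What is different here is the passage from bounds to fixed points. A homotopy of the renormalization operator destroys the nesting of successive cycles, and real bounds depend on that nesting. We therefore consider a closed chain of $p$ consecutive periods, with $p$ a large prime, and deform it at one link only. The rest of the chain remains a true orbit of renormalization, so the Main Proposition applies, and the fixed point index turns out to be $1$. A congruence of the type found by Zabreiko and Krasnosel'ski\u{\i} \cite{ZK} and Steinlein \cite{Ste} then carries the index back to a single period.

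\section{Preliminaries}

\subsection{The Koebe Principle}

A non-constant Pick function $g$ on $V$ has positive derivative and non-negative Schwarzian derivative, and it maps $\C_V$ into $\C_{g(V)}$. The Pick property is preserved by compositions and convex combinations. By Montel's theorem, $\cP$ is compact for locally uniform convergence. Restricting functions to $[1/3,2/3]$, we regard $\cP$ as a compact convex subset of the Banach space $C[1/3,2/3]$.

An interval $V\supset J$ is a {\it $\tau$-scaled neighbourhood} of $J$ if each component of $V\setminus J$ has length at least $\tau|J|$. We use the Koebe Principle for inverse branches (see \cite[Section IV.1]{dMvS}).

\begin{KP}
Let $V$ be a $\tau$-scaled open neighbourhood of $J$, and let $g$ or $-g$ be a bounded non-constant Pick function on $V$. Then $g(V)$ is a $\tau^2/(1+2\tau)$-scaled neighbourhood of $g(J)$, and $|g'(x)/g'(y)|\le(1+1/\tau)^2$ for $x,y\in J$.
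\end{KP}

In particular, $g|_J$ has slope constant $(1+1/\tau)^2$.

\subsection{Slope constants}

\begin{lemma}\label{slopes}
\begin{itemize}
\item[1)] Slope constants are preserved by restriction and by affine changes of coordinates, and they multiply under composition.
\item[2)] For $K\ge1$ the set $\cK_K$ is convex and contains the identity. If $\psi\in\cK_K$, then $\psi^{-1}$ is $K$-Lipschitz.
\item[3)] Each inverse branch of $Q_j$ has slope constant $B$. For an inflection this refers to the whole inverse map. The map $Q_j$ is $B/\gamma$-Lipschitz.
\item[4)] If $L$ and $J$ are adjacent intervals, $|L|\ge\tau|J|$, and $g$ has slope constant $K$ on $L\cup J$, then
$$|g(L)|\ge\frac{\tau}{K(1+\tau)}\,|g(J)| .$$
\end{itemize}
\end{lemma}

\begin{proof}
Parts 1) and 2) follow directly from \eqref{slope}. For 4), take $J_1=L$ and $J_2=L\cup J$.

For 3), let $J$ be an interval on which $Q_j$ is monotone, and let $d$ be the largest distance from $c_j$ to a point of $J$. On $J$ we have $|Q_j'|\le A\ell_j\max\{1,\kappa_j\}d^{\ell_j-1}$. On the other hand,
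$$|Q_j(J)|/|J|\ge \tfrac12A\min\{1,\kappa_j\}d^{\ell_j-1},$$
whether or not $J$ contains $c_j$. Hence $|Q_j'|\le B|Q_j(J)|/|J|$ on $J$, which is \eqref{slope} for the inverse. Taking for $J$ a maximal interval of monotonicity gives the Lipschitz bound.
\end{proof}

\subsection{The factors of the renormalization}

Let $\xi:I\to J$ be an affine bijection and $g$ a continuous strictly monotone map on $J$. The {\it zoom} $Z(g;\xi)$ is the increasing homeomorphism of $I$ obtained by composing $g\circ\xi$ with an affine map.

Let $i$ be a non-folding index in the box $j$. We write
$$g_i=Q_j^{-1}\circ\psi_j$$
for the corresponding inverse branch of $f$. If $j$ is a fold and $i$ is the pair $(j,k)$, we take the left branch of $Q_j^{-1}$ when $k<k_j$ and the right branch when $k>k_j$. For $0\le m<b$ and $j=i_m\bmod b$, define
\begin{equation}\label{GS}
\begin{gathered}
G_m=Z(g_{i_m+1};\xi_{i_m+2})\circ\dots\circ Z(g_{i_{m+1}-1};\xi_{i_{m+1}}),\\
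S_m=Z(\psi_j;\xi_{i_m+1})\circ G_m .
\end{gathered}
\end{equation}
An empty composition is the identity.

\begin{lemma}\label{factors}
The renormalization $\cR_\omega f$ has inverse factors $S_m$. Its critical values $v'_m$ are determined by
$$v_j=\xi_{i_m+1}(G_m(v_m')),\qquad j=i_m\bmod b .$$
If all $\psi_j$ are in $\cP$, then so are all $S_m$. If all $\psi_j$ are in $\cK_K$, then all $S_m$ are in $\cK_{(KB)^N}$.
\end{lemma}

\begin{proof}
The map $G_m$ is the inverse of $f^{\,i_{m+1}-i_m-1}:U_{i_m+1}\to U_{i_{m+1}}$, written in the charts. Therefore \eqref{ren} equals $S_m^{-1}$ composed with an affine rescaling of $Q_j|_{U_{i_m}}$. This rescaling is a standard map with the data listed in $\omega\Sigma$. The formula for the critical values follows.

If $i$ is a non-central index in the box $j$, then $v_j$ is not in the interior of $U_{i+1}$. On $U_{i+1}$ the branch $g_i$ is therefore $\psi_j$ followed, up to affine maps, by the Pick function $y\mapsto y^{1/\ell_j}$, $y>0$. So all the zooms in \eqref{GS} are in $\cP$. The last claim follows from Lemma \ref{slopes}.
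\end{proof}

We will also use the usual rule for iterating renormalization. Suppose that $f$ has a cycle $(U_i)$ with $n$ intervals per box, and that $\cR_\omega f$ has a cycle with $n'$ intervals per box. Transport the intervals of the second cycle in the box $m+1$ to $U_{i_{m+1}}$ by the chart, and pull them back to $U_i$ for $i_m<i<i_{m+1}$. The result is a cycle of $f$ with $nn'$ intervals per box, contained in $\bigcup U_i$. The renormalization associated with it is the second renormalization of $f$. It has the same inverse factors, since both are normalizations of the same compositions of inverse branches.

\section{Estimates for maps with a cycle}

In this section we show that a cycle of a fixed type cannot degenerate while the slope constants stay bounded. Throughout, $(U_i)$ is an $\omega$-cycle of $f$. For each $i$ let $i'<i$ be the last folding index before $i$, and put
$$E_i=f^{\,i-i'}(U_{i'})\subset U_i .$$
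This is a non-degenerate interval, and one of its endpoints is $\xi_i(0)$.

\begin{lemma}\label{images}
Suppose that $\cR_\omega f$ is essential. Then $f$ is essential, and $f(E_i)=E_{i+1}$ for all $i$. If $i$ is folding, then $E_i$ contains one of the two parts into which the critical point divides $U_i$, and each of these parts has length at least $\gamma|U_i|$.
\end{lemma}

\begin{proof}
Let $i$ be folding, in the box $j$. Definition \ref{essential} for $\cR_\omega f$ says that $c_j\in E_i$. Hence $E_i$ contains the part of $U_i$ between $\xi_i(0)$ and $c_j$, and $f(E_i)=f(U_i)=E_{i+1}$. For the other indices $f(E_i)=E_{i+1}$ holds by definition. The endpoints of $U_i$ have the same image, so
\begin{equation}\label{central}
U_i=[c_j-rc_j,\;c_j+r(1-c_j)],\qquad r=|U_i| .
\end{equation}
This gives the bound on the lengths. Finally, the orbit segment that reaches $c_j\in E_i$ from the previous folding interval passes through the box of the fold preceding $j$. So $f$ is essential.
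\end{proof}

\begin{lemma}\label{nondeg}
Given $\Sigma$, $\omega$ and $K$, there is $\eps>0$ with the following property. If the inverse factors of $f$ are in $\cK_K$ and $\cR_\omega f$ is essential, then for all $i$
$$|E_i|\ge\eps|U_i|,\qquad |U_i|\ge\eps,\qquad U_i\subset[\eps,1-\eps].$$
The constant $\eps$ can be chosen locally uniformly in $\Sigma$.
\end{lemma}

\begin{proof}
If $i$ is not folding, then $g_i$ has slope constant $KB$ and maps the pair $E_{i+1}\subset U_{i+1}$ onto the pair $E_i\subset U_i$. By Lemma \ref{images}, it follows that $|E_i|/|U_i|\ge\gamma(KB)^{-N}$ for all $i$.

The map $f$ is Lipschitz with constant $L=KB/\gamma$. By \eqref{central}, $|Q_0(U_0)|=t_0|U_0|^{\ell_0}$, and so $|E_1|\le K|U_0|^{\ell_0}$. Hence there is $C\ge1$, depending only on $K$, $B$ and $N$, such that
\begin{equation}\label{around}
|U_{i+1}|\le C|U_i|\ \text{ for all } i,\qquad |U_1|\le C|U_0|^{\ell_0}.
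\end{equation}
Going once around the cycle gives $|U_0|\le C^N|U_0|^{\ell_0}$. Since $\ell_0>1$, this bounds $|U_0|$ from below. As $|U_0|\le C^{N}|U_i|$, all the lengths are bounded below by some $\eps_1>0$.

Now let $y\in U_i$ be at distance $d$ from an endpoint of its box. After at most $b$ iterates, that endpoint is mapped to the left endpoint $0$ of a box, and its later iterates are also left endpoints. Since $n\ge2$, we can choose $k$ with $b\le k\le 2N$ such that $U_{i+k}$ is not the leftmost interval in its box. Then $\eps_1\le f^k(y)\le L^{2N}d$, which bounds $d$ from below.
\end{proof}

\section{{\it A priori} bounds}

We pull back a neighbourhood of the shortest $E_i$ around the cycle. The pull-backs meet critical points a bounded number of times, and between these times the Koebe Principle applies.

\begin{proof}[Proof of the Main Proposition]
We treat the indices as integers, with $U_{i+N}=U_i$. Among the $n$ intervals $E_i$ in the box $I_0$, let $E_a$ be a shortest one. Let $V_a$ be the concentric open interval of length $3|E_a|$. Since $|E_a|\le1/n$, the hypothesis gives $V_a\subset(0,1)$. For $i<a$, let $V_i$ be the component of $f^{-1}(V_{i+1})$ that contains $E_i$. It is an open subinterval of $(0,1)$. Call $i$ {\it critical} if $V_i$ contains the critical point of its box. By Lemma \ref{images}, every folding index is critical.

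\medskip
\noindent{\it 1) There are few critical indices.}
By the choice of $a$, the interval $V_a$ contains no $E_{i'}$ with $i'\not\equiv a \pmod N$. Since $f(E_i)=E_{i+1}$ for all $i$, it follows that
\begin{equation}\label{noother}
V_i\ \text{ contains no } E_{i'}\text{ with } i'\not\equiv i \pmod N .
\end{equation}

Let $i<a$ be a critical index in the box $j$, and let $i'$ be the central index of this box. Suppose first that $j$ is a fold and $i\not\equiv i'$. Then $V_i$ contains the part of $U_{i'}$ that lies between $c_j$ and $E_i$. So $V_{i+1}\supset E_{i'+1}$, which contradicts \eqref{noother}. Thus in the box of a fold only the central index is critical.

If $j$ is an inflection, then $V_i$ contains every interval of the cycle that lies between $U_i$ and $U_{i'}$. By \eqref{noother}, $U_i$ is $U_{i'}$ or one of its two neighbours. Altogether, at most $3b$ of any $N$ consecutive indices are critical.

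Consequently, if $i$ is not folding, $g_i$ maps $V_{i+1}$ homeomorphically onto $V_i$. If $i$ is not critical, then moreover $v_j\notin V_{i+1}$, and $\pm g_i$ is a Pick function on $V_{i+1}$. Suppose that $i'<i''\le a$, that no index strictly between them is critical, and that $j$ is the box of $i'$. Then
\begin{equation}\label{Gamma}
\Gamma=\psi_j\circ g_{i'+1}\circ\dots\circ g_{i''-1}
\end{equation}
is, up to sign, a Pick function on $V_{i''}$, and $\Gamma(V_{i''})=\psi_j(V_{i'+1})$.

\medskip
\noindent{\it 2) Pulling back the space.}
Let $a'$ be the largest folding index less than $a$. Put $J_i=E_i$ for $a'<i\le a$, and $J_i=U_i$ for $i\le a'$. We claim that there is $\tau=\tau(b,B)>0$ such that $V_i$ is a $\tau$-scaled neighbourhood of $J_i$ for every critical $i$ in $[a'-N,a)$.

The interval $V_a$ is a $1$-scaled neighbourhood of $J_a$. Suppose that $i''$ is $a$ or a critical index, and that $V_{i''}$ is a $\tau_1$-scaled neighbourhood of $J_{i''}$. Let $i'$ be the largest critical index below $i''$, and let $j$ be its box. The Koebe Principle, applied to \eqref{Gamma}, shows that $\psi_j(V_{i'+1})$ is a $\tau_2$-scaled neighbourhood of $\psi_j(J_{i'+1})$, where $\tau_2=\tau_1^2/(1+2\tau_1)$. Put $\tau_3=\tau_2/(B(1+\tau_2))$.

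If $j$ is an inflection, apply $Q_j^{-1}$. By Lemma \ref{slopes}, $V_{i'}$ is a $\tau_3$-scaled neighbourhood of $J_{i'}$.

If $j$ is a fold, then $i'$ is folding. The interval $Q_j(U_{i'})=\psi_j(E_{i'+1})$ lies in $\psi_j(J_{i'+1})$ and has the same left endpoint. So $\psi_j(V_{i'+1})$ extends to the left of $Q_j(U_{i'})$ by at least $\tau_2|Q_j(U_{i'})|$. Apply part 4) of Lemma \ref{slopes} to both inverse branches of $Q_j$. Together with \eqref{central}, this shows that $V_{i'}$ is a $\gamma\tau_3$-scaled neighbourhood of $U_{i'}=J_{i'}$.

The range $[a'-N,a)$ contains at most $2N$ indices, and hence at most $6b$ critical ones. The claim follows.

\medskip
\noindent{\it 3) The bound on the factors.}
For $i\le a'$ we have $U_i\subset V_i$, so all central indices in $[a'-N,a']$ are critical. They divide this range into the $b$ segments that define the maps $S_m$. Up to affine changes of coordinates, $S_m$ is the map
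$$\psi_j\circ g_{i_m+1}\circ\dots\circ g_{i_{m+1}-1}\quad\text{on } U_{i_{m+1}},$$
where $i_m$ and $i_{m+1}$ now denote the ends of the corresponding segment. Cut this composition at the critical indices. We obtain at most $3b$ inverse branches of standard maps, and at most $3b+1$ maps of the form \eqref{Gamma}, each restricted to an interval $U_{i''}$ with $i''$ critical. The former have slope constant $B$. The latter have slope constant $(1+1/\tau)^2$, by step 2) and the Koebe Principle. Since $S_m\in\cP$, we conclude that $S_m\in\cK_{K_0}$ with
$$K_0=\big(B(1+1/\tau)^2\big)^{3b+1}.\qedhere$$
\end{proof}

\begin{cor}\label{periodic}
Consider a periodic orbit of renormalization whose maps are essential, have inverse factors in $\cP$, and have cycles contained in $(0,1)$. Then all their inverse factors are in $\cK_{K_0}$.
\end{cor}

\begin{proof}
There is $\eta>0$ such that the cycles of all maps of the orbit lie in $[\eta,1-\eta]$. For every $M$, each map of the orbit is the $M$-th renormalization of a map of the orbit. The corresponding cycle has at least $2^M$ intervals per box and lies in $[\eta,1-\eta]$. Take $M$ with $2^{-M}\le\eta$ and apply the Main Proposition.
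\end{proof}

\section{Periodic points of renormalization}

Let $Y$ be a compact convex subset of a Banach space, $O\subset Y$ a relatively open set, and $\Phi:O\to Y$ a continuous map whose set of fixed points is compact. The {\it fixed point index} $\ind(\Phi,O)\in\Z$ is then defined (see \cite[\S12]{GD}). We use the following standard properties.
\begin{itemize}
\item[--] It vanishes if there are no fixed points, and it equals $1$ for a constant map with value in $O$.
\item[--] It does not change when $O$ is replaced by a smaller open set containing the fixed points, or under a homotopy whose fixed points form a compact set.
\item[--] It is multiplicative for Cartesian products.
\item[--] If $\Phi$ takes values in a compact convex set $Y'\subset Y$, it equals the index of $\Phi|_{O\cap Y'}$ in $Y'$.
\end{itemize}
We also need the following form of the mod $p$ theorem; compare \cite{ZK,Ste,MN}. A proof is given in the Appendix.

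\begin{thm}\label{modp}
Let $H:O^3\to Y$ be continuous. For $p\ge1$ define $\Phi_p:O^p\to Y^p$ by
$$\Phi_p(z)_k=H(z_{k-1},z_k,z_{k+1}),\qquad k\in\Z/p\Z .$$
If $p$ is an odd prime and the set of fixed points of $\Phi_p$ is compact, then
$$\ind(\Phi_p,O^p)\equiv\ind(\Phi_1,O)\pmod p .$$
\end{thm}

\subsection{One renormalization as a system of equations}

Fix $\Sigma$ and $\omega$. We will treat the cycle as an unknown. Let $\overline W$ be the set of systems $x=(U_i)$ of closed, possibly degenerate, intervals $U_i\subset I_{i\bmod b}$ in the order prescribed by $\omega$: in each box, the right endpoint of an interval does not exceed the left endpoint of the next. With the endpoints as coordinates, $\overline W$ is a compact convex polytope. Let $W\subset\overline W$ consist of the systems of non-degenerate intervals, and let $W^\circ\subset W$ consist of those contained in $(0,1)$. For $x\in W$ the charts $\xi_i$ are defined, with the orientations prescribed by $\omega$.

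Put $Y=\cP^b\times I^b\times\overline W$. Let $O\subset Y$ be the relatively open set of points $z=(\psi,s,x)$ such that no $\psi_j$ is constant, $s_j>0$ for every fold $j$, and $x\in W^\circ$. For $z\in O$ define
$$v_j(z)=\xi_{i+1}(s_j),\qquad t_j=\psi_j(v_j(z))\in(0,1),$$
where $i$ is the central index of the box $j$. These parameters determine the standard maps $Q_j$ and the branches $g_i$. If the $\psi_j$ are homeomorphisms of $I$, they determine a map $f(z)$ of signature $\Sigma$.

If $j$ is a fold, then $\pi_j(k_j)=n$ and $s_j>0$. So every interval in $I_{j+1}$ other than the rightmost one lies strictly to the left of $v_j(z)$, and the branches $g_i$ are defined on the intervals $U_{i+1}$. We can therefore define the {\it pull-back} $T(z)=(\tilde U_i)$ by
$$\tilde U_i=\begin{cases} g_i(U_{i+1}), & i \text{ not folding},\\[2pt]
\{y\in I: Q_j(y)\ge\psi_j(\min U_{i+1})\}, & i\text{ folding, in the box } j.\end{cases}$$
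The monotonicity properties of the $\pi_j$ imply that $T(z)\in W$.

Formulas \eqref{GS} make sense for all $z\in O$. As in Lemma \ref{factors}, they define homeomorphisms $G_m(z)$ and $S_m(z)$ of $I$ that belong to $\cP$. These depend continuously on $z$ in the uniform norm.

Let $w\in I^b$ be a vector of proposed critical values for the renormalization. Let $\theta_m$ be the thresholds of Definition \ref{essential} for the signature $\omega\Sigma$, the inverse factors $S(z)$, and the critical values $w_m$ at the inflections. Put $w^*_m=w_m$ if $m$ is an inflection of $\omega\Sigma$, and $w_m^*=\max\{w_m,\theta_m\}$ if it is a fold. Finally, define $\sigma(z,w)\in I^b$ by
$$\sigma_j(z,w)=G_m(z)(w^*_m),\qquad j=i_m\bmod b .$$
The maps $v$, $T$, $S$ and $\sigma$ are continuous, also as functions of the signature.

\begin{lemma}\label{solutions}
Let $z=(\psi,s,x)\in O$, where the $\psi_j$ are homeomorphisms of $I$. Suppose that $T(z)=x$, and that $\sigma(z,w)=s$ for some $w\in I^b$.
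\begin{itemize}
\item[1)] The system $x$ is an $\omega$-cycle of $f(z)$. The renormalization $\cR_\omega f(z)$ has inverse factors $S(z)$ and critical values $w^*$. Both $f(z)$ and $\cR_\omega f(z)$ are essential.
\item[2)] For each $K$, all such $z$ with $\psi\in\cK_K^b$ lie in a compact subset of $O$.
\end{itemize}
\end{lemma}

\begin{proof}
The equation $T(z)=x$ and the definition of $v(z)$ give the defining properties of an $\omega$-cycle. Lemma \ref{factors} identifies the renormalization. It is essential by the definition of $w^*$, and $f(z)$ is essential by Lemma \ref{images}.

For 2), note that $s_j=|E_{i+1}|/|U_{i+1}|$ when $i$ is the folding index of the box $j$. So Lemma \ref{nondeg} keeps these $s_j$, the lengths of the intervals, and their distances to $\{0,1\}$ bounded below. Also, $\psi_j(2/3)-\psi_j(1/3)\ge1/(3K)$.
\end{proof}

Write $\one=(1,\dots,1)\in I^b$, and let $T^0(x)=T(\id,\one,x)$.

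\begin{lemma}\label{thurston}
$\ind(T^0,W^\circ)=1$.
\end{lemma}

\begin{proof}
The formulas for $T^0$ define a continuous map on all of $W$. A fixed point in $W$ is a cycle of a map whose inverse factors are the identity. All critical values of its renormalization equal $1$, so the renormalization is essential. By Lemma \ref{nondeg} the fixed point is in $W^\circ$. Hence it suffices to compute $\ind(T^0,W)$.

Choose $x_*\in W$, and consider the solutions $x\in W$ of
$$x=(1-\lambda)T^0(x)+\lambda x_*,\qquad 0\le\lambda\le1 .$$
If $\lambda\ge1/2$, the intervals of $x$ are at least half as long as those of $x_*$. If $\lambda\le1/2$, then $|\tilde U_i|\le2|U_i|$. Since $s=\one$, the standard maps send $\tilde U_i$ onto $U_{i+1}$ for every $i$. Therefore
$$|U_{i+1}|\le (B/\gamma)|\tilde U_i|\le(2B/\gamma)|U_i|,\qquad |U_1|\le|\tilde U_0|^{\ell_0}\le2^{\ell_0}|U_0|^{\ell_0}.$$
These are inequalities of the form \eqref{around}, and again they bound all lengths from below. So the fixed points of the homotopy form a compact subset of $[0,1]\times W$. At $\lambda=1$ the map is constant.
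\end{proof}

\subsection{Closed chains}

Let $\omega_h$ and $\Sigma_h$ be as in Theorem A, with $\Sigma_q=\Sigma_0$, and extend both sequences periodically. Let $Y_h$ and $O_h$ be the spaces constructed above for $(\Sigma_h,\omega_h)$. When applied to a point $z_h=(\psi^h,s^h,x^h)\in O_h$, the symbols $v$, $T$, $S$, $\sigma$ and $f$ refer to this pair.

Given $p\ge1$, put $M=pq$ and $\mathbf O_p=\prod_{h\in\Z/M\Z}O_h$. For $\lambda=(\lambda_h)\in[0,1]^M$, define $\Phi^\lambda_p:\mathbf O_p\to\prod Y_h$ by
$$\Phi_p^\lambda(z)_h=\big((1-\lambda_h)S(z_{h-1})+\lambda_h\,\id,\ \ \sigma(z_h,w^h),\ \ T(z_h)\big),$$
where
$$w^h=(1-\lambda_{h+1})\,v(z_{h+1})+\lambda_{h+1}\one .$$
Thus inverse factors are passed forward along the chain, and critical values are passed backward. The parameter $\lambda_h$ loosens the link between the levels $h-1$ and $h$. We write $\Phi_p=\Phi_p^0$. If each block of $q$ consecutive levels is viewed as one variable, $\Phi_p$ has the form required in Theorem \ref{modp}.

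Let $z$ be a fixed point of $\Phi^\lambda_p$. Each $\psi^h_j$ is a convex combination of increasing homeomorphisms of $I$, so Lemma \ref{solutions} applies at every level. In particular, all the maps $f(z_h)$ and their renormalizations are essential. Suppose that $\lambda_{h+1}=0$. Then $w^h$ is the vector of critical values of the essential map $f(z_{h+1})$, whose inverse factors are $S(z_h)$. Hence $(w^h)^*=w^h$. We have shown that
\begin{equation}\label{link}
\lambda_{h+1}=0\quad\Longrightarrow\quad\cR_{\omega_h}f(z_h)=f(z_{h+1}).
\end{equation}

In particular, a fixed point of $\Phi_p$ gives a periodic orbit of renormalization. By Corollary \ref{periodic}, all its inverse factors are in $\cK_{K_0}$. By Lemma \ref{solutions}, the set of fixed points of $\Phi_p$ is therefore compact, and $\ind(\Phi_p,\mathbf O_p)$ is defined for every $p$.

\begin{prop}\label{large}
For all sufficiently large $p$, $\ind(\Phi_p,\mathbf O_p)=1$.
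\end{prop}

\begin{proof}
Let $\eps_0$ be the constant of Lemma \ref{nondeg} for $\Sigma_0$, $\omega_0$ and $K_0$. Take $p\ge2$ with $2^{-p}<\eps_0/2$. Let $\Omega\subset\mathbf O_p$ be the open set on which all intervals of $x^0$ lie in $(\eps_0/2,1-\eps_0/2)$. It contains all fixed points of $\Phi_p$.

We move $\lambda$ from $(0,\dots,0)$ to $(1,\dots,1)$ in two stages. First $\lambda_0$ goes from $0$ to $1$, while the other coordinates remain $0$. Then the other coordinates go from $0$ to $1$, while $\lambda_0=1$. Let $z\in\Omega$ be a fixed point of $\Phi_p^\lambda$ for some $\lambda$ on this path. We claim that
\begin{equation}\label{start}
\psi^0\in\cK_{K_0}^b .
\end{equation}

In the second stage $\psi^0=\id$, and there is nothing to prove. In the first stage, \eqref{link} shows that $f(z_0),\dots,f(z_{M-1})$ are successive renormalizations. So $\cR_{\omega_{M-1}}f(z_{M-1})$ is the $M$-th renormalization of $f(z_0)$. It is essential, and its inverse factors are $S(z_{M-1})$. The corresponding cycle of $f(z_0)$ has at least $2^M\ge2^p$ intervals per box. It is contained in $x^0$, and hence in $[2^{-p},1-2^{-p}]$. By the Main Proposition, $S(z_{M-1})\in\cK_{K_0}^b$. Since $\cK_{K_0}$ is convex and contains the identity, \eqref{start} follows.

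By \eqref{start}, Lemma \ref{factors} and induction on $h$, we have $\psi^h\in\cK^b_{K_h}$ for $0\le h<M$, with constants $K_h$ that do not depend on $z$ or $\lambda$. By Lemma \ref{solutions}, each $z_h$ stays in a fixed compact subset of $O_h$. By \eqref{start} and Lemma \ref{nondeg}, the intervals of $x^0$ lie in $[\eps_0,1-\eps_0]$. Thus the fixed points of the homotopy in $\Omega$ form a compact set, and
$$\ind(\Phi_p,\mathbf O_p)=\ind(\Phi_p,\Omega)=\ind(\Phi_p^{(1,\dots,1)},\Omega).$$

Since $G_m(1)=1$, we have $\sigma(z,\one)=\one$, and so
$$\Phi_p^{(1,\dots,1)}(z)_h=(\id,\one,T(z_h)).$$
By Lemma \ref{nondeg}, all fixed points of this map in $\mathbf O_p$ lie in $\Omega$. Its index equals that of its restriction to the convex set on which $\psi^h=\id$ and $s^h=\one$ for all $h$. The restriction is the Cartesian product of the maps $T^0$ of the $M$ levels. By Lemma \ref{thurston} the index is $1$.
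\end{proof}

\begin{proof}[Proof of Theorem A]
The condition $\Sigma_q=\Sigma_0$ is necessary, because $\cR_\omega f$ has signature $\omega\Sigma$. Assume that it holds. By Theorem \ref{modp} and Proposition \ref{large}, $\ind(\Phi_1,\mathbf O_1)\equiv1\pmod p$ for all large primes $p$. Therefore
\begin{equation}\label{one}
\ind(\Phi_1,\mathbf O_1)=1 ,
\end{equation}
and $\Phi_1$ has a fixed point $z$. By \eqref{link}, $f=f(z_0)$ is a periodic point of the required type. Its inverse factors are in $\cK_{K_0}$ by Corollary \ref{periodic}.

It remains to check analyticity at the endpoints of $I$. At every level the cycle lies in $(0,1)$, and so do the critical values. The formula for the critical values in Lemma \ref{factors} then shows that each $v_j$ is an interior point of its interval of the cycle. Hence it belongs to no other interval of the cycle. So each zoom in \eqref{GS} extends to a non-constant Pick function on an open interval containing $I$. The same is true of $\psi^0=S(z_{q-1})$.
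\end{proof}

\begin{proof}[Proof of Theorem B]
The set $\mathbf O_1$ does not depend on $\mu$, and $\Phi_1$ depends continuously on $\mu$. The constants $K_0$ and $\eps$ can be chosen uniformly along the path. Hence the set $\mathcal F\subset[0,1]\times\mathbf O_1$ of pairs $(\mu,z)$, where $z$ is a fixed point for the parameter $\mu$, is compact.

Suppose that no component of $\mathcal F$ meets both $\{\mu=0\}$ and $\{\mu=1\}$. Then $\mathcal F$ is the union of two disjoint compact sets $\mathcal F_0$ and $\mathcal F_1$, where $\mathcal F_0$ contains all points with $\mu=0$ and none with $\mu=1$. Choose an open neighbourhood of $\mathcal F_0$ in $[0,1]\times\mathbf O_1$ whose closure misses $\mathcal F_1$. By homotopy invariance, the index of $\Phi_1$ on the slices of this neighbourhood does not depend on $\mu$. It is $1$ for $\mu=0$, by \eqref{one}, and it is $0$ for $\mu=1$. This is a contradiction.

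So some component of $\mathcal F$ projects onto $[0,1]$. Its image under $(\mu,z)\mapsto(\mu,f(z_0))$ is the required set. This map is continuous for the uniform topology, because $\psi^0=S(z_{q-1})$ on $\mathcal F$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Theorem \ref{modp}]
We first reduce to finite dimensions. All coordinates of all fixed points of $\Phi_p$ lie in a compact subset of $O$. Choose an open set $O'\subset Y$ that contains this subset and whose closure lies in $O$. In the maximum norm, $\Phi_p$ moves every point of the boundary of $(O')^p$ by at least some $\delta>0$. The same then holds for $\Phi_1$ on the boundary of $O'$.

A Schauder projection, followed by a slight contraction, gives a continuous map $\varpi$ from $Y$ into the relative interior of a finite-dimensional convex polytope $Y'\subset Y$, such that $\|\varpi(y)-y\|<\delta$ for all $y$. Replacing $H$ by $\varpi\circ H$ changes neither index. Let $D$ be the intersection of $O'$ with the relative interior of $Y'$, viewed as an open subset of some $\R^d$. The two indices are now the Brouwer degrees of $A=\id-\Phi_p$ on $D^p$ and of its restriction to the diagonal $\Delta\subset(\R^d)^p$. The map $A$ commutes with the cyclic shift of the coordinates.

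Next we perturb $A$, keeping this symmetry. Approximate $H$ by a smooth map and add a small generic constant, so that the zeros of $A|_\Delta$ become non-degenerate. At these finitely many zeros, the derivative $DA$ commutes with the shift, and so it preserves $\Delta$ and $\Delta^\perp$. Add to $A$ a small generic multiple of the orthogonal projection onto $\Delta^\perp$. Then these points become non-degenerate zeros of $A$ itself. The remaining zeros are at a positive distance from $\Delta$. Since $p$ is prime, the shift acts freely off $\Delta$. So a small equivariant perturbation supported away from $\Delta$ makes the remaining zeros non-degenerate as well.

The zeros off the diagonal form orbits of length $p$, and $\det DA$ is constant on each orbit. Their total contribution to the degree is a multiple of $p$. At a zero on the diagonal, the complexification of $\Delta^\perp$ splits into the eigenspaces of the shift for the non-trivial $p$-th roots of unity. Since $p$ is odd, these eigenspaces form complex conjugate pairs. The map $DA$ preserves each of them, and it has conjugate determinants on the members of a pair. Hence $\det(DA|_{\Delta^\perp})>0$, and the zero contributes the same sign to the degrees of $A$ and of $A|_\Delta$. The congruence follows.
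\end{proof}

\end{document}
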